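\documentclass[12pt]{article}
\usepackage{amsfonts, amsmath, amssymb, amsthm, enumitem, hyperref}

\title{\scshape Amplification and Absorption for Any Number of Almost Commuting Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{prop}{Proposition}[section]
\newtheorem{corollary}[prop]{Corollary}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lemma}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[prop]{Remark}
\newtheorem{example}[prop]{Example}
\newtheorem{defn}[prop]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{{\mathcal A}}
\newcommand{\B}{{\mathcal B}}
\newcommand{\Com}{{\mathcal C}}
\newcommand{\M}{{\mathcal M}}
\newcommand{\Lc}{{\mathcal L}}
\newcommand{\Hc}{{\mathcal H}}
\newcommand{\Pc}{{\mathcal P}}
\newcommand{\ve}{\varepsilon}
\newcommand{\rank}{\operatorname{rank}}

\begin{document}
\maketitle

\begin{abstract}
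Let $A_1,\dots,A_d\in M_n(\C)$ be contractions, with no assumption of normality or on their adjoints. We prove that if they almost commute in the normalized Hilbert--Schmidt norm, then the amplifications $A_i\otimes I_m$ are close in that norm to commuting diagonalizable contractions. The multiplicity $m$ depends only on $d$ and the accuracy. This answers Rosenthal's question up to a bounded multiplicity for any number of matrices, and answers it without amplification in the hyperfinite II$_1$ factor.

If the $A_i$ almost commute in the operator norm, then the $A_i\otimes I_m$ become close in the operator norm to commuting contractions after we add a commuting direct summand of arbitrarily small relative dimension.

For unitary or self-adjoint matrices, a negligible increase of the dimension suffices without amplification. In particular $\Z^d$ is flexibly stable in the operator norm for all $d$, which answers a question of Lubotzky and Salomon. More generally, a countable amenable group is flexibly stable in the operator norm if and only if it is Hilbert--Schmidt stable.
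\end{abstract}

\section{Introduction}

By Lin's theorem (\cite{Lin}), two self-adjoint contractions in $M_n(\C)$ that almost commute in the operator norm are close to commuting self-adjoint matrices, uniformly in $n$. The optimal estimate is due to Kachkovskiy and Safarov (\cite{KS}). Herrera (\cite{Herrera}) showed how to preserve symmetries in this theorem. His tool is a characterization, in terms of projections, of the pairs $U,B$ that are close to commuting pairs of the same type. There $B$ is arbitrary, but $U$ must be unitary or self-adjoint because the construction runs on its spectral projections.

The questions that started the subject, due to Rosenthal (\cite{Rosenthal}) for the Hilbert--Schmidt norm and Halmos (\cite{Halmos}) for the operator norm, include arbitrary matrices. In the operator norm there are counterexamples (\cite{Voiculescu, Davidson, Choi, EL89}). In the normalized Hilbert--Schmidt norm
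\[\|A\|_2=\left(\tfrac1n\operatorname{Tr}(A^\ast A)\right)^{1/2},\]
the answer is positive for any fixed number of normal matrices (\cite{HadwinLi, Glebsky}; see \cite{FK, BK} for estimates). It is also positive for a pair in which one matrix is normal (\cite{Ioana}). Ioana (\cite{Ioana}) disproved the variant in which $A$ must commute with both $B$ and $B^\ast$, and pointed out that the original question was open when neither matrix is normal.

We treat any number of arbitrary matrices in both norms. Our main result, stated for matrices, is the following.

\begin{thm}\label{HS matrix}
For every $d\geq1$ and $\ve>0$ there are $\delta>0$ and an integer $m\geq 1$, both independent of $n$, with the following property. If $A_1,\dots,A_d\in M_n(\C)$ are contractions with $\|[A_i,A_j]\|_2\leq\delta$ for all $i,j$, then there are commuting diagonalizable contractions $A_1',\dots,A_d'\in M_{mn}(\C)$ with
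\[\|A_i'-A_i\otimes I_m\|_2\leq\ve.\]
They can be chosen so that for every contraction $B$ with $\|[A_i,B]\|_2\leq\delta$ for all $i$, some contraction $B'$ that commutes with all the $A_i'$ satisfies $\|B'-B\otimes I_m\|_2\leq\ve$.
\end{thm}

The same statement holds in every tracial von Neumann algebra (Theorem \ref{HS vN}). In the hyperfinite II$_1$ factor, almost commuting contractions are close to commuting contractions with no amplification (Corollary \ref{McDuff}). Any finite group of symmetry maps in the sense of \cite{Herrera} can be respected (Corollary \ref{symmetry}).

For the operator norm, Davidson (\cite{davidson}) proved an absorption theorem: two almost commuting self-adjoint matrices become nearly commuting once a suitable commuting pair is added as a direct summand. We obtain this for arbitrary tuples (Lemma \ref{absorb}). After amplification the summand can be made negligible:

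\begin{thm}\label{norm matrix}
For every $d\geq 1$ and $\ve>0$ there are $\delta>0$ and $m\geq1$, independent of $n$, with the following property. If $A_1,\dots,A_d\in M_n(\C)$ are contractions with $\|[A_i,A_j]\|\leq\delta$, then for some $0\leq k\leq\ve mn$ there are commuting contractions $C_i\in M_k(\C)$ and commuting contractions $A_i'\in M_{mn+k}(\C)$ with
\[\|A_i'-(A_i\otimes I_m)\oplus C_i\|\leq\ve.\]
\end{thm}

Lubotzky and Salomon (\cite{LS}) proved that two almost commuting unitaries are close to corners of commuting unitaries of negligibly larger size. In their terminology, $\Z^2$ is flexibly stable in the operator norm. Their proof uses that the winding number is the only obstruction for pairs. They asked whether $\Z^3$ is flexibly stable, and what happens for abelian and amenable groups. The gluing argument behind Theorem \ref{norm matrix} gives the following two results.

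\begin{thm}\label{unitary matrix}
For every $d\geq1$ and $\ve>0$ there is a $\delta>0$, independent of $n$, with the following property. Let $U_1,\dots,U_d\in M_n(\C)$ be unitaries (resp.\ self-adjoint contractions) with $\|[U_i,U_j]\|\leq\delta$. Then for some $0\leq k\leq\ve n$ there are commuting unitaries (resp.\ self-adjoint contractions) $U_i'\in M_{n+k}(\C)$ and matrices $C_i\in M_k(\C)$ with $\|U_i'-U_i\oplus C_i\|\leq\ve$.
\end{thm}

\begin{thm}\label{amenable}
A countable amenable group is flexibly stable in the operator norm if and only if it is Hilbert--Schmidt stable.
\end{thm}

\begin{remark}
The summand in Theorem \ref{norm matrix} cannot be omitted. Amplification multiplies the winding number of Voiculescu's unitaries by $m$, so the obstruction of \cite{EL89} survives it.

Some amplification is necessary in Theorem \ref{HS matrix} when $d\geq5$ (Example \ref{necessary}). That example uses the requirement that the $A_i'$ be diagonalizable. This paper does not decide whether $m=1$ is possible without that requirement. Also, our proof uses an ultraproduct and gives no explicit values of $\delta$ and $m$.
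\end{remark}

The paper has three parts. Sections \ref{Brown section}--\ref{amplification section} concern operators that commute exactly in a tracial von Neumann algebra. Section \ref{HS section} applies this to an ultraproduct and proves Theorem \ref{HS matrix}. Sections \ref{absorption section} and \ref{flexible section} pass from the Hilbert--Schmidt norm to the operator norm.

Here is the idea of the first part. We replace spectral projections by finitely many idempotents, which are easy to lift from an ultraproduct. Haagerup--Schultz subspaces separate distant parts of the spectrum of an operator. After a small change of inner product they leave a remainder $N$ whose spectral radius is tiny, although its norm need not be. Amplification lets us add a small shift which dominates the spectrum of $N$ and makes the sum diagonalizable. Both steps carry along the entire commutant of the operator, so they can be iterated for any number of operators.

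\begin{example}
Suppose that $N^2=0$, and fix a small $\sigma>0$. Let $C$ be the $k\times k$ block companion matrix of
\[(u+N)^k-\sigma^k=u^k+kNu^{k-1}-\sigma^k.\]
Then $(N\otimes I_k+C)^k=\sigma^kI$, so $N\otimes I_k+C$ is diagonalizable. It commutes with $B\otimes I_k$ whenever $B$ commutes with $N$. Apart from its last column, $C$ is a shift of norm one, which is a relatively small perturbation if $\|N\|$ is large. However, the last column contains the large entry $-kN$. In Section \ref{amplification section} we find a similarity that makes $C$ a contraction and barely moves the operators $B\otimes I_k$.
\end{example}

\section{Determinants and Brown Measure}\label{Brown section}

A \emph{tracial von Neumann algebra} is a von Neumann algebra $\A\subset B(\Hc)$ with a faithful normal tracial state $\tau$. We put $\|A\|_2=\tau(A^\ast A)^{1/2}$ and give $M_m(\A)=\A\otimes M_m(\C)$ its normalized trace, also called $\tau$.

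For a projection $E\in\A$ and $T\in E\A E$, let
\[L_E(T)=\lim_{t\to0^+}\tau\big(E\log(|T|+tI)\big)\in[-\infty,\infty),\]
and write $L=L_I$. Thus $e^{L}$ is the Fuglede--Kadison determinant. The \emph{Brown measure} $\mu_T$ is the probability measure on the spectrum of $T$ determined by $L(T-\lambda I)=\int\log|z-\lambda|\,d\mu_T(z)$. In a nonzero corner it is computed with the normalized trace. We use the following standard facts (\cite{FugledeKadison, Brown, HS07}).
\begin{enumerate}[label=(D\arabic*)]
\item\label{D1} $L(ST)=L(S)+L(T)$, $L(T^\ast)=L(T)$, and $L(I+T^\ast T)=L(I+TT^\ast)$.
\item\label{D2} $L$ is increasing on positive elements. If $T_n\geq0$ decrease strongly to $T$, then $L(T_n)\to L(T)$.
\item\label{D3} If $F=I-E$ and $FTE=0$, then $L(T)=L_E(ETE)+L_F(FTF)$ and $\mu_T=\tau(E)\mu_{ETE}+\tau(F)\mu_{FTF}$.
\end{enumerate}

\begin{thm}[\cite{HS09}, Theorem 1.1]\label{HS projections}
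Let $T\in\A$ and let $\Omega\subset\C$ be a Borel set. Among the $T$-invariant projections $E\in\A$ for which $E=0$ or $\mu_{ETE}$ is concentrated on $\Omega$, there is a largest one, $E(T,\Omega)$. It has trace $\mu_T(\Omega)$, and its range is invariant under every operator that commutes with $T$.
\end{thm}

In \cite{HS09} this is stated for II$_1$ factors. The general case follows by a trace-preserving embedding of $\A$ into such a factor, since a hyperinvariant projection belongs to the von Neumann algebra generated by $T$.

We need to convert information about the Brown measure into a bound on a norm. The operators $Q_n$ below are those of Rota's similarity theorem (\cite{Rota}). The use of determinants is suggested by the noncommutative Szeg\H{o} theorem (see \cite{BL}).

\begin{lemma}\label{gramian}
Suppose that $\mu_T$ is concentrated on the open unit disk. Then there is an injective positive $P\in\A$ such that $TPT^\ast\leq P$, and $BPB^\ast\leq\|B\|^2P$ for every $B\in\A$ that commutes with $T$.
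\end{lemma}
\begin{proof}
Let $Q_n=\sum_{j=0}^nT^{\ast j}T^j$. The operators $P_n=Q_n^{-1}$ decrease strongly to some $P\geq0$. For positive invertible $Q,Q'$ we have
\[B^\ast QB\leq Q'\iff\|Q^{1/2}BQ'^{-1/2}\|\leq1\iff BQ'^{-1}B^\ast\leq Q^{-1}.\]
Now $T^\ast Q_nT\leq Q_{n+1}$, and $B^\ast Q_nB\leq Q_n$ for every contraction $B$ that commutes with $T$. Passing to the limit gives both inequalities for $P$.

It remains to show that $P$ is injective. Let $E$ be its support and $F=I-E$. From $FTPT^\ast F\leq FPF=0$ we get $FTE=0$. With respect to $E,F$ we can therefore write
\[T=\begin{pmatrix}T_1&Y\\0&T_2\end{pmatrix},\qquad R_n:=EQ_nE=\sum_{j=0}^nT_1^{\ast j}T_1^j.\]
Since $Q_{n+1}=I+T^\ast Q_nT$, and similarly for $R_n$, \ref{D1} gives
\begin{equation}\label{increments}
\begin{split}
L(Q_{n+1})-L(Q_n)&=L(P_n+TT^\ast),\\
L_E(R_{n+1})-L_E(R_n)&=L_E(R_n^{-1}+T_1T_1^\ast).
\end{split}
\end{equation}
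In the identity $Q_n(E+P_nF)=Q_nE+F$, both $E+P_nF$ and $Q_nE+F$ are block triangular. Hence
\[L(Q_n)=L_E(R_n)-L_F(FP_nF).\]
The operators $FP_nF$ decrease, so the first increment in (\ref{increments}) is at least the second. The first is also nonnegative.

Next, $P\leq Q_n^{-1}$ gives $P^{1/2}R_nP^{1/2}=P^{1/2}Q_nP^{1/2}\leq E$, so $P\leq R_n^{-1}$ in $E\A E$. Put $\ell=L_E(P+T_1T_1^\ast)$. We have shown that $L(P_n+TT^\ast)\geq\max(0,\ell)$. By \ref{D2},
\[L(P+TT^\ast)\geq\max(0,\ell).\]
On the other hand,
\[P+TT^\ast=ZZ^\ast\quad\text{for}\quad Z=\begin{pmatrix}(P+T_1T_1^\ast)^{1/2}&Y\\0&T_2\end{pmatrix},\]
so $L(P+TT^\ast)=\ell+2L_F(T_2)$. It follows that $\ell$ is finite and that $L_F(T_2)\geq0$.

If $F\neq0$, then $\mu_{T_2}$ is concentrated on the open unit disk by \ref{D3}. This gives $L_F(T_2)=\tau(F)\int\log|z|\,d\mu_{T_2}<0$, a contradiction. So $F=0$.
\end{proof}

\section{Deformations of the Commutant}\label{deformation section}

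For $A\in\A$, let $\Com(A)=\{B\in\A:AB=BA\}$. This is a unital algebra that need not be self-adjoint.

\begin{defn}
An element is \emph{diagonalizable} if it is annihilated by a nonzero polynomial with simple roots.

Let $\Com\subset\A$ be a unital subalgebra. An \emph{$\ve$-deformation of $\Com$ of multiplicity $m$} is a unital algebra homomorphism $\theta:\Com\to M_m(\A)$ such that
\[\|\theta(B)\|\leq\|B\|,\qquad\|\theta(B)-B\otimes I_m\|_2\leq\ve\|B\|\qquad\text{for all }B\in\Com.\]
\end{defn}

When deformations are composed, the errors add and the multiplicities multiply. A deformation maps diagonalizable elements to diagonalizable elements.

Commuting diagonalizable elements $X_1,\dots,X_d$ can be written as $X_i=\sum_j\lambda_{ij}e_j$. Here the $e_j$ are polynomials in the $X_i$ and form a \emph{system of idempotents}, meaning a finite family of idempotents with sum $I$ and $e_je_l=0$ for $j\neq l$. In particular, a sum of commuting diagonalizable elements is diagonalizable.

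The next result is an approximate Dunford decomposition. An exact one can fail, because Haagerup--Schultz subspaces of disjoint sets can make a zero angle and the associated idempotents are then unbounded (\cite{Schultz, DKU}).

\begin{prop}\label{dunford}
Let $A\in\A$ and $r,\ve>0$. There are an $\ve$-deformation $\theta$ of $\Com(A)$ of multiplicity $1$ and a diagonalizable $D\in\A$ such that $D$ commutes with $\theta(\Com(A))$ and $\theta(A)-D$ has spectral radius at most $r$.
\end{prop}
\begin{proof}
Choose disjoint Borel sets $\Omega_1,\dots,\Omega_s$ of positive $\mu_A$-measure and total measure $1$, with $\Omega_j\subset\{z:|z-\lambda_j|<r\}$ for some $\lambda_j$. Put $E_j=E(A,\Omega_j)$, $G_0=0$ and $G_j=E_1\vee\dots\vee E_j$.

By maximality, $G_{j-1}\leq E(A,\Omega_1\cup\dots\cup\Omega_{j-1})$. If the invariant projection $G_{j-1}\wedge E_j$ were nonzero, then by \ref{D3} the restriction of $A$ to it would have Brown measure concentrated on each of two disjoint sets. So $G_{j-1}\wedge E_j=0$. By Kaplansky's formula, $F_j=G_j-G_{j-1}$ is equivalent to $E_j$. Comparing traces gives $\sum_jF_j=I$. Choose $V_j\in\A$ with $V_j^\ast V_j=F_j$ and $V_jV_j^\ast=E_j$.

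Each $B\in\Com(A)$ leaves the range of $E_j$ invariant. Apply Lemma \ref{gramian} to $r^{-1}(A-\lambda_jI)E_j$ in $E_j\A E_j$. We obtain $P_j\geq0$ with support $E_j$ such that
\[(A-\lambda_jI)P_j(A-\lambda_jI)^\ast\leq r^2P_j,\qquad BP_jB^\ast\leq\|B\|^2P_j\quad(B\in\Com(A)).\]
The operator $W_j=P_j^{1/2}V_j$ has right support $F_j$, and $W_jW_j^\ast=P_j$. By Douglas' factorization lemma there is a unique $\pi_j(B)\in F_j\A F_j$ with $BW_j=W_j\pi_j(B)$, and
\[\|\pi_j(B)\|\leq\|B\|,\qquad\|\pi_j(A)-\lambda_jF_j\|\leq r.\]
By uniqueness, $\pi=\sum_j\pi_j$ is a unital homomorphism. It is contractive, and $W=\sum_jW_j$ satisfies $BW=W\pi(B)$. The support of $WW^\ast=\sum_jP_j$ is $I$. Since $\A$ is finite, $W=U|W|$ with $U$ unitary and $|W|$ injective.

For $t>0$ define
\[W_t=U(W^\ast W+tI)^{1/2},\quad\theta(B)=W_t\pi(B)W_t^{-1},\quad D=W_t\Big(\sum_j\lambda_jF_j\Big)W_t^{-1}.\]
The assertions about $D$ follow by similarity. The homomorphism $\theta$ is contractive because
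\[\pi(B)^\ast W_t^\ast W_t\pi(B)=W^\ast B^\ast BW+t\pi(B)^\ast\pi(B)\leq\|B\|^2W_t^\ast W_t.\]
Finally, $K=WW_t^{-1}$ satisfies $BK=K\theta(B)$, so
\[\|\theta(B)-B\|_2=\|(I-K)\theta(B)-B(I-K)\|_2\leq2\|B\|\,\|I-K\|_2.\]
As $t\to0^+$, the contractions $K=U|W|(|W|^2+tI)^{-1/2}U^\ast$ tend to $I$ strongly. Any sufficiently small $t$ therefore works.
\end{proof}

\section{Diagonalization by Amplification}\label{amplification section}

Let $H^2$ be the Hardy space of the unit circle in the variable $u$. Let $S$ be multiplication by $u$ on $H^2$, and let $P_+$ be the projection of $L^2$ onto $H^2$. We identify $\C^k$ with the subspace $\Pc_k\subset H^2$ of polynomials of degree less than $k$. The orthogonal projection onto $\Pc_l$ is denoted by $\Pi_l$.

The first lemma says that division by a polynomial with very small roots hardly changes the low coefficients.

\begin{lemma}\label{division}
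Let $0<\sigma\leq1/4$, $k\geq1$ and $p_w(u)=(u+w)^k-\sigma^k$. There are operators $R(w):H^2\to\Pc_k$ and $C(w):\Pc_k\to\Pc_k$, holomorphic in norm for $|w|<3/4$, such that:
\begin{enumerate}[label=(\roman*)]
\item $R(w)$ is the identity on $\Pc_k$.
\item $R(w)S=C(w)R(w)$ and $(wI+C(w))^k=\sigma^kI$.
\item $\|\Pi_lR(w)-\Pi_l\|\leq4^k\sigma^{k-l}$ for $|w|\leq\sigma$ and $0\leq l\leq k$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $|w|<3/4$ the roots of $p_w$ lie in the open unit disk. For $f\in H^2$ put $g=P_+(f/p_w)$ and
\[R(w)f=f-p_wg=p_w\cdot(I-P_+)(f/p_w).\]
The first expression has only nonnegative frequencies and the second has only frequencies below $k$. So $R(w)f\in\Pc_k$. The map $w\mapsto1/p_w\in L^\infty$ is holomorphic, and hence so is $R$. If $f\in\Pc_k$, then $f/p_w$ has only negative frequencies, which gives (i).

Let $C(w)=R(w)S|_{\Pc_k}$. Since $R(w)$ annihilates $p_wH^2$, we have $R(w)S=C(w)R(w)$ and $p_w(C(w))R(w)=R(w)p_w(S)=0$. This gives (ii).

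For (iii), note that $\Pi_l(f-R(w)f)=\Pi_l((\Pi_lp_w)g)$. On the unit circle,
\[|\Pi_lp_w|\leq\sigma^k+\sum_{j<l}\binom kj\sigma^{k-j}\leq2^k\sigma^{k-l},\qquad|p_w|\geq(3/4)^k-(1/4)^k\geq2^{-k}.\]
The second bound gives $\|g\|\leq2^k\|f\|$, and (iii) follows.
\end{proof}

It is essential in the next result that $\sigma$ does not depend on $\|N\|$.

\begin{prop}\label{shift}
For each $\ve\in(0,1)$ there is a $\sigma>0$ with the following property. Let $N\in\A$ have spectral radius less than $\sigma$. Then there are an $\ve$-deformation $\theta$ of $\Com(N)$, of some multiplicity $k$, and a contraction $Z\in M_k(\A)$ that commutes with $\theta(\Com(N))$, such that
\[(\theta(N)+Z)^k=\sigma^kI.\]
\end{prop}
\begin{proof}
Put $\gamma=\ve^2/8$ and $\sigma=8^{-1/\gamma}$. If $\Phi(w)=\sum_jw^j\Phi_j$ is an operator-valued function that is holomorphic near $\{|w|\leq\sigma\}$, define
\[\Phi(N)=\sum_jN^j\otimes\Phi_j=\frac1{2\pi i}\oint_{|w|=\sigma}(wI-N)^{-1}\otimes\Phi(w)\,dw.\]
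This substitution respects sums and products. It satisfies $\|\Phi(N)\|\leq c\max_{|w|=\sigma}\|\Phi(w)\|$, where $c$ depends only on $N$ and $\sigma$.

Substitute $N$ into the functions of Lemma \ref{division} to obtain $R:\Hc\otimes H^2\to\Hc\otimes\C^k$ and $C\in M_k(\A)$. Then $(N\otimes I_k+C)^k=\sigma^kI$ and $CR=R(I\otimes S)$. For $B\in\Com(N)$, the operator $B\otimes I_k$ commutes with $C$, and $(B\otimes I_k)R=R(B\otimes I)$.

The operator $RR^\ast$ belongs to $M_k(\A)$. It satisfies $RR^\ast\geq I$ because $R$ is the identity on $\Hc\otimes\Pc_k$. Put
\[G=(RR^\ast)^{1/2},\qquad\theta(B)=G^{-1}(B\otimes I_k)G,\qquad Z=G^{-1}CG.\]
The algebraic assertions follow by similarity. The bounds $\|Z\|\leq1$ and $\|\theta(B)\|\leq\|B\|$ follow from
\begin{align*}
CG^2C^\ast&=R(I\otimes SS^\ast)R^\ast\leq G^2,\\
(B\otimes I_k)G^2(B\otimes I_k)^\ast&=R(BB^\ast\otimes I)R^\ast\leq\|B\|^2G^2.
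\end{align*}

It remains to choose $k$. Let $K=G^{-1}$, so that $0\leq K\leq I$ and $\theta(B)K=K(B\otimes I_k)$. As in Proposition \ref{dunford},
\begin{equation}\label{K estimate}
\|\theta(B)-B\otimes I_k\|_2\leq2\|B\|\,\|I-K\|_2\leq2\|B\|\big(1-\tau(K^2)\big)^{1/2}.
\end{equation}
Take $l=\lfloor(1-\gamma)k\rfloor$ and $\Pi=I\otimes\Pi_l\in M_k(\A)$. Since $4^k\sigma^{k-l}\leq2^{-k}$, Lemma \ref{division}(iii) gives
\[\|\Pi G\|=\|\Pi R\|\leq b_k:=1+c2^{-k}.\]
Hence $G\Pi G\leq b_k^2I$, that is, $\Pi\leq b_k^2K^2$. So $\tau(K^2)\geq l/(kb_k^2)$, and this lower bound tends to $1-\gamma$ as $k\to\infty$. For large $k$ we have $1-\tau(K^2)\leq2\gamma$, and then (\ref{K estimate}) is at most $\ve\|B\|$.
\end{proof}

\begin{thm}\label{exact}
Let $A_1,\dots,A_d\in\A$ be commuting contractions, let $\Com=\bigcap_i\Com(A_i)$, and let $\ve\in(0,1)$. There are an $\ve$-deformation $\theta$ of $\Com$, of some multiplicity $m$, and commuting diagonalizable $X_1,\dots,X_d\in M_m(\A)$ that commute with $\theta(\Com)$ and satisfy
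\[\|X_i\|<1,\qquad\|X_i-\theta(A_i)\|\leq\ve.\]
\end{thm}
\begin{proof}
First let $d=1$ and $A=A_1$. Put $\rho=\ve/3$, and let $\sigma$ be given by Proposition \ref{shift} for $\ve/2$. By Proposition \ref{dunford} there are an $\ve/2$-deformation $\theta_1$ and a diagonalizable $D$ commuting with its image, such that $N=\rho^{-1}(\theta_1(A)-D)$ has spectral radius less than $\sigma$. Both $D$ and $\theta_1(\Com)$ lie in $\Com(N)$.

Let $\theta_2$ and $Z$ be given by Proposition \ref{shift} for $N$, and put $\theta=\theta_2\circ\theta_1$. The operator
\[X_0=\theta(A)+\rho Z=\theta_2(D)+\rho\big(\theta_2(N)+Z\big)\]
commutes with $\theta(\Com)$. It is a sum of two commuting diagonalizable elements, so it is diagonalizable. Since $\|X_0\|\leq1+\rho$, the operator $X_1=X_0/(1+2\rho)$ has norm less than $1$ and lies within $3\rho$ of $\theta(A)$.

For general $d$ we use the one-variable case $d$ times, each time with $\ve/d$. Suppose that $\theta$ and $X_1,\dots,X_{j-1}$ have been constructed. The algebra $\Com(\theta(A_j))$ contains $\theta(\Com)$ and $X_1,\dots,X_{j-1}$. Apply the one-variable case to $\theta(A_j)$ to get $\theta'$ and $X_j$. Then replace $\theta$ by $\theta'\circ\theta$, and $X_i$ by $\theta'(X_i)$ for $i<j$. Since $\theta'$ is a contractive unital homomorphism, the algebraic relations and operator norm bounds already obtained persist.
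\end{proof}

\section{Almost Commuting Operators in the Hilbert--Schmidt Norm}\label{HS section}

Let $\A_n$ be tracial von Neumann algebras and $\omega$ a free ultrafilter. Let $\B$ be the $C^\ast$-algebra of bounded sequences $(T_n)$ with $T_n\in\A_n$, and let $\mathcal J$ be the ideal of those with $\lim_\omega\|T_n\|_2=0$. The quotient $\M=\B/\mathcal J$ is again a tracial von Neumann algebra.

The following lemma is a tracial relative of the lifting results for algebraic contractions in \cite{LoringShulman}.

\begin{lemma}\label{lift}
Let $X_1,\dots,X_d\in\M$ be commuting diagonalizable elements with $\|X_i\|<1$. They have contractive lifts $\tilde X_i=\sum_j\lambda_{ij}\tilde e_j$, where $(\tilde e_j)$ is a system of idempotents in $\B$. Moreover, every $Y\in\M$ with $\|Y\|<1$ that commutes with the $X_i$ has a contractive lift that commutes with the $\tilde X_i$.
\end{lemma}
\begin{proof}
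Write $X_i=\sum_j\lambda_{ij}e_j$, where the $e_j$ form a system of nonzero idempotents and are polynomials in the $X_i$. Then $|\lambda_{ij}|<1$. The operator $Q=\sum_je_j^\ast e_j$ is positive and invertible, and $Qe_j=e_j^\ast Q$. So the $f_j=Q^{1/2}e_jQ^{-1/2}$ are orthogonal projections with sum $I$. With $D_i=\sum_j\lambda_{ij}f_j$ we have $X_i=Q^{-1/2}D_iQ^{1/2}$, and hence $D_iQD_i^\ast\leq Q$.

Lift the $f_j$ to orthogonal projections $\tilde f_j$ with sum $I$, which is possible in a tracial ultraproduct. Lift $Q$ to a positive invertible $Q_0$. Put
\[\tilde D_i=\sum_j\lambda_{ij}\tilde f_j,\qquad H=\sum_i\big(\tilde D_iQ_0\tilde D_i^\ast-Q_0\big)_+\in\mathcal J,\]
\[\tilde Q=Q_0+\sum_{\alpha\in\Z_{\geq0}^d}\tilde D^\alpha H(\tilde D^\alpha)^\ast.\]
The series converges in norm to an element of $\mathcal J$, and
\[\tilde Q-\tilde D_i\tilde Q\tilde D_i^\ast\geq Q_0-\tilde D_iQ_0\tilde D_i^\ast+H\geq0.\]
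So the idempotents $\tilde e_j=\tilde Q^{-1/2}\tilde f_j\tilde Q^{1/2}$ lift the $e_j$, and the resulting $\tilde X_i$ are contractions.

Now let $\tilde Y$ be any lift of $Y$. Since $Y$ commutes with the $e_j$, the element $Y_0=\sum_j\tilde e_j\tilde Y\tilde e_j$ is also a lift. Let $(h_\nu)$ be an approximate unit of $\mathcal J$ that is quasicentral in $\B$ (\cite{Arveson}). Each $Y_\nu=\sum_j\tilde e_j(I-h_\nu)Y_0\tilde e_j$ lifts $Y$ and commutes with the $\tilde e_j$. Also $\|Y_\nu-(I-h_\nu)Y_0\|\to0$ and $\|(I-h_\nu)Y_0\|\to\|Y\|<1$. So some $Y_\nu$ is a contraction.
\end{proof}

Theorem \ref{HS matrix} is the case $\A=M_n(\C)$ of the next result.

\begin{thm}\label{HS vN}
For every $d\geq1$ and $\ve>0$ there are $\delta>0$ and $m\geq1$ with the following property. Let $A_1,\dots,A_d$ be contractions in a tracial von Neumann algebra $\A$ with $\|[A_i,A_j]\|_2\leq\delta$. Then there are a system of at most $m$ idempotents $e_j\in M_m(\A)$ with $\|e_j\|\leq m$, and contractions $A_i'=\sum_j\lambda_{ij}e_j$, such that:
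\begin{enumerate}[label=(\roman*)]
\item $\|A_i'-A_i\otimes I_m\|_2\leq\ve$ for all $i$.
\item For every contraction $B\in\A$ with $\|[A_i,B]\|_2\leq\delta$ for all $i$, there is a contraction $B'\in M_m(\A)$ that commutes with all the $A_i'$ and satisfies $\|B'-B\otimes I_m\|_2\leq\ve$.
\end{enumerate}
\end{thm}
\begin{proof}
Suppose that this fails for some $d$ and $\ve\in(0,1)$. For each $n$ choose a counterexample $(A_{i,n})_i$ in $\A_n$ for the parameters $\delta=1/n$ and $m=n!$. These sequences define commuting contractions $A_i\in\M$.

Apply Theorem \ref{exact} with $\ve/4$ to obtain $\theta$, of some multiplicity $k$, and $X_1,\dots,X_d$. Then $\|X_i-A_i\otimes I_k\|_2\leq\ve/2$. The algebra $M_k(\M)$ is the ultraproduct of the $M_k(\A_n)$, so Lemma \ref{lift} gives lifts $(X_{i,n})_n$. The number and the norms of their idempotents are bounded independently of $n$.

For all $n$ in some set belonging to $\omega$, the contractions $X_{i,n}\otimes I_{n!/k}$ therefore satisfy every requirement except possibly (ii). So (ii) fails for these $n$. Choose a contraction $B_n$ that witnesses the failure, and put $B_n=0$ for the other $n$.

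The class $B$ of $(B_n)$ commutes with the $A_i$. By Lemma \ref{lift}, $(1-\ve/4)\theta(B)$ lifts to contractions $Y_n$ that commute with the $X_{i,n}$. We have $\lim_\omega\|Y_n-B_n\otimes I_k\|_2\leq\ve/2$. The operators $Y_n\otimes I_{n!/k}$ now contradict the choice of the $B_n$.
\end{proof}

Let $\mathcal R$ denote the hyperfinite II$_1$ factor.

\begin{corollary}\label{McDuff}
For every $d\geq 1$ and $\ve>0$ there is a $\delta>0$ with the following property. Let $\A$ be a II$_1$ factor with $\A\cong\A\,\overline\otimes\,\mathcal R$, for instance $\A=\mathcal R$. If $A_1,\dots,A_d\in\A$ are contractions with $\|[A_i,A_j]\|_2<\delta$, then there are commuting contractions $A_i'\in\A$ with $\|A_i'-A_i\|_2\leq\ve$.
\end{corollary}
\begin{proof}
Take $\delta$ and $m$ from Theorem \ref{HS vN} for $\ve/2$. By amplifying we may assume that $m\geq2$. Write $\mathcal R$ as an infinite tensor product of copies of $M_m(\C)$. Then $\A$ has an increasing sequence of von Neumann subalgebras $\A_l$ with $\|\cdot\|_2$-dense union, each of which commutes with a unital copy of $M_m(\C)$. For large $l$, the conditional expectations of the $A_i$ onto $\A_l$ are within $\ve/2$ of the $A_i$ and have commutators of $2$-norm at most $\delta$. Apply Theorem \ref{HS vN} in $\A_l$ and use $M_m(\A_l)\subset\A$.
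\end{proof}

The symmetry maps on $M_n(\C)$, in the sense of \cite{Herrera}, are the compositions of a unitary conjugation with the identity, the transpose, complex conjugation or the adjoint. Such a map $\varphi$ extends to a symmetry map $\varphi^{(k)}$ on $M_n(\C)\otimes M_k(\C)$. The extension applies $\varphi$ to each block and, if $\varphi$ is anti-multiplicative, also transposes the array of blocks. Amplification makes it easy to preserve these symmetries.

\begin{corollary}\label{symmetry}
In Theorem \ref{HS matrix}, suppose that $G$ is a finite group of symmetry maps and that $\varphi(A_i)=\zeta_i(\varphi)A_i$ with $|\zeta_i(\varphi)|=1$ for all $\varphi\in G$. Let $\lambda$ be the left regular representation of $G$, and put
\[\hat\varphi=\operatorname{Ad}(I_{mn}\otimes\lambda(\varphi))\circ\varphi^{(m|G|)}.\]
Then there are commuting contractions $A_i''$ with $\|A_i''-A_i\otimes I_{m|G|}\|_2\leq\ve$ and $\hat\varphi(A_i'')=\zeta_i(\varphi)A_i''$ for all $\varphi\in G$.
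\end{corollary}
\begin{proof}
If $A_i=0$, take $A_i''=0$. Otherwise put $A_i''=\bigoplus_{\psi\in G}Y_{i,\psi}$, where $Y_{i,\psi}=\zeta_i(\psi)^{-1}\psi^{(m)}(A_i')$. Symmetry maps preserve commutativity and both norms. So the $A_i''$ are commuting contractions, and $\|Y_{i,\psi}-A_i\otimes I_m\|_2=\|A_i'-A_i\otimes I_m\|_2$. Finally, $\zeta_i(\varphi\psi)I=\zeta_i(\varphi)\varphi(\zeta_i(\psi)I)$ gives $\varphi^{(m)}(Y_{i,\psi})=\zeta_i(\varphi)Y_{i,\varphi\psi}$.
\end{proof}

\begin{example}\label{necessary}
We show that Theorem \ref{HS matrix} fails with $m=1$ for $d=5$, and hence for all $d\geq5$, even if the $A_i$ commute exactly. This is a metric version of the dimension count of Gerstenhaber and Guralnick (\cite{Gerstenhaber, Guralnick}).

Let $n=2l\geq32$, and give $M_n(\C)^5$ the norm $(\sum_i\|A_i\|_2^2)^{1/2}$. Consider the commuting tuples
\[A_i=\begin{pmatrix}0&Z_i\\0&0\end{pmatrix},\qquad Z_i\in M_l(\C),\quad\|Z_i\|\leq1.\]
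On at least half the volume of the $\|\cdot\|_2$-unit ball of $M_l(\C)$, the operator norm is bounded by a universal constant. By comparing volumes, we can therefore find at least $(c/\ve)^{10l^2}$ such tuples that are $4\ve$-separated, where $c>0$ is universal.

The closure $\mathcal V$ of the set of commuting diagonalizable $5$-tuples is an irreducible component of the variety of commuting $5$-tuples. It has complex dimension $q=n^2+4n\leq 9l^2/2$. Its degree is at most $2^{5n^2}$, by B\'ezout's inequality for quadrics in $\C^{5n^2}$. Let $v_q$ be the volume of the unit ball of $\C^q$. The part of $\mathcal V$ in a ball of radius $t$ centered on $\mathcal V$ has volume between $v_qt^{2q}$ and $\deg(\mathcal V)v_qt^{2q}$ (see \cite{Chirka}).

Suppose that $\ve<1/2$ and that each of our tuples is within $\ve$ of $\mathcal V$. We obtain $(c/\ve)^{10l^2}$ disjoint open balls of radius $\ve$, centered on $\mathcal V$ and contained in the ball of radius $4$ about $0$. Hence
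\[(c/\ve)^{10l^2}\leq2^{20l^2}(4/\ve)^{9l^2}.\]
This is false once $\ve$ is smaller than a universal constant.
\end{example}

\section{Absorption in the Operator Norm}\label{absorption section}

In this section a \emph{tuple} is a $d$-tuple of contractions on a finite dimensional Hilbert space, and its \emph{size} is the dimension of that space. It is \emph{$\delta$-commuting} if all its commutators have operator norm at most $\delta$.

We write $A\approx_\ve X$ if there is a unitary $U$ with $\|U^\ast X_iU-A_i\|\leq\ve$ for all $i$. We write $A\prec_\ve X$ if there is an isometry $V$ with
\[\|X_iV-VA_i\|\leq\ve,\qquad\|X_i^\ast V-VA_i^\ast\|\leq\ve\qquad\text{for all }i.\]
If $C$ is the compression of $X$ to the orthogonal complement of the range of $V$, then
\begin{equation}\label{summand}
A\prec_\ve X\quad\Longrightarrow\quad A\oplus C\approx_{2\ve}X.
\end{equation}
All constants below are independent of the size.

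\begin{lemma}\label{model}
For every $d$ and $\ve\in(0,1)$ there are $\delta>0$ and $k\geq2$ with the following property. If $A$ is $\delta$-commuting of size $n$, then $A\prec_\ve X$ for a commuting tuple $X$ of size $k^dn$ with $X_i^k=0$ for all $i$.
\end{lemma}
\begin{proof}
Put $r=1-\ve/2$, $c=\ve/10$ and $a_i=rA_i$. Let $\mathcal F$ be the space of $\C^n$-valued polynomials in $z_1,\dots,z_d$ modulo $z_1^k,\dots,z_d^k$, with the $\ell^2$ norm of the coefficients. Let $S_i$ be multiplication by $z_i$. Define $T:\mathcal F\to\C^n$ by $T(z^\alpha\xi)=a_1^{\alpha_1}\cdots a_d^{\alpha_d}\xi$.

The $\alpha$-th entry of the row $TS_i-a_iT$ has norm at most $|\alpha|r^{|\alpha|}\delta$ if $\alpha_i<k-1$, and at most $r^{|\alpha|}$ if $\alpha_i=k-1$. Hence, summing over $\alpha\in\Z^d_{\geq0}$,
\[\|TS_i-a_iT\|^2\leq\delta^2\sum_\alpha|\alpha|^2r^{2|\alpha|}+\sum_{|\alpha|\geq k-1}r^{2|\alpha|}.\]
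Choose $k$ and $\delta$ so that $\|TS_i-a_iT\|\leq c^2$.

Now give $\mathcal F$ the new Hilbert norm $(\|Tf\|^2+c^2\|f\|^2)^{1/2}$. From here on, operator norms and adjoints refer to it. Then
\[\|TS_i-a_iT\|\leq c,\qquad\|S_i\|\leq1+c.\]
Let $J$ embed $\C^n$ as the constant polynomials. Since $TJ=I$, the map $V=(1+c^2)^{-1/2}J$ is an isometry. Since $T(S_iJ-Ja_i)=0$, we have $\|S_iJ-Ja_i\|\leq2c$. Also $J^\ast f=Tf+c^2f(0)$, so $\|J^\ast-T\|\leq c$ and $\|J^\ast S_i-a_iJ^\ast\|\leq4c$.

The commuting contractions $X_i=S_i/(1+c)$ satisfy $\|X_i-S_i\|\leq c$. Both errors in the definition of $\prec$ are therefore at most $5c+(1-r)=\ve$.
\end{proof}

The next proof is the familiar telescoping argument along a homotopy (compare \cite{VoiculescuQD}).

\begin{lemma}\label{absorb}
For every $d$ and $\ve\in(0,1)$ there are $\delta>0$ and $K$ with the following property. If $A$ is $\delta$-commuting of size $n$, then $A\oplus D\approx_\ve0_n\oplus D$ for a commuting tuple $D$ of size at most $Kn$.
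\end{lemma}
\begin{proof}
Let $s=\lceil5/\ve\rceil$ and $A^{(j)}=(1-j/s)A$. By Lemma \ref{model} for $\ve/5$ and (\ref{summand}), there are commuting tuples $X^{(j)}$ of size $k^dn$ and tuples $C^{(j)}$ with $A^{(j)}\oplus C^{(j)}\approx_{2\ve/5}X^{(j)}$. For $D=\bigoplus_{j=1}^sX^{(j)}$ we get
\begin{align*}
A\oplus D&\approx_{2\ve/5}A^{(0)}\oplus\bigoplus_{j=1}^s\big(A^{(j)}\oplus C^{(j)}\big)\approx_0 0_n\oplus\bigoplus_{j=1}^s\big(A^{(j-1)}\oplus C^{(j)}\big)\\
&\approx_{3\ve/5}0_n\oplus D.\qedhere
\end{align*}
\end{proof}

The summand in Lemma \ref{absorb} is much larger than $A$. We will apply absorption only on the small subspace where a Hilbert--Schmidt approximation is poor in the operator norm. To isolate that subspace we use a slowly varying cutoff, as in \cite{Berg, Arveson}.

\begin{lemma}\label{cutoff}
For every $s\geq 1$ and $\ve>0$ there is a $K$ with the following property. Let $Y_1,\dots,Y_s\in M_n(\C)$ be contractions and let $\Lc\subset\C^n$ be a subspace. Then there are $H_0,H_1\geq0$ such that
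\[H_0^2+H_1^2=I,\qquad H_1\Lc=0,\qquad\rank H_0\leq K\dim\Lc,\]
and $\|[H_0,Y_i]\|,\|[H_1,Y_i]\|\leq\ve$ for all $i$.
\end{lemma}
\begin{proof}
Let $q=\lceil\pi/\ve\rceil$, $\Lc_{-1}=0$, $\Lc_0=\Lc$ and $\Lc_{j+1}=\Lc_j+\sum_i(Y_i\Lc_j+Y_i^\ast\Lc_j)$ for $j\geq0$. Let $E_j$ be the projection onto $\Lc_j\ominus\Lc_{j-1}$ for $0\leq j<q$, and let $E_q$ be the projection onto $\Lc_{q-1}^\perp$. Each $Y_i$ is block tridiagonal with respect to the $E_j$. Put
\[H_0=\sum_{j=0}^q\cos\Big(\frac{\pi j}{2q}\Big)E_j,\qquad H_1=\sum_{j=0}^q\sin\Big(\frac{\pi j}{2q}\Big)E_j.\]
Each commutator consists of two block diagonals, each of norm at most $\pi/(2q)$. Finally, $\rank H_0\leq(2s+1)^q\dim\Lc$.
\end{proof}

\begin{lemma}\label{glue}
For every $d$ and $\ve\in(0,1)$ there are $\delta>0$ and $K$ with the following property. Let $A$ be $\delta$-commuting of size $n$, and let $A'$ be a commuting tuple with $\|A_i'-A_i\|_2\leq\beta$ for all $i$. Then $A\prec_\ve A'\oplus X'$ for a commuting tuple $X'$ of size at most $K\beta^2n$.
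\end{lemma}
\begin{proof}
Put $\eta=\ve/3$. Take $\delta$, $k$, $X$ and the isometry $V$ from Lemma \ref{model} for $\eta$. Let $\Lc$ be the span of the spectral subspaces for $(\eta,\infty)$ of all the operators $|A_i'-A_i|$ and $|(A_i'-A_i)^\ast|$. Then $\dim\Lc\leq2d\beta^2n/\eta^2$. Take $H_0,H_1$ from Lemma \ref{cutoff} for $A_1,\dots,A_d$, $\Lc$ and $\eta$.

Let $\mathcal N$ be the smallest subspace that contains the range of $VH_0$ and is invariant under the $X_i$. The $X_i$ commute and $X_i^k=0$, so $\dim\mathcal N\leq k^d\rank H_0$. The restriction $X'=X|_{\mathcal N}$ is thus a commuting tuple of the required size.

Define the isometry $W:\C^n\to\C^n\oplus\mathcal N$ by $W\xi=(H_1\xi,VH_0\xi)$. The range of $H_1$ is orthogonal to $\Lc$, so
\begin{align*}
\|A_i'H_1-H_1A_i\|&\leq\|(A_i'-A_i)H_1\|+\|[A_i,H_1]\|\leq2\eta,\\
\|X_iVH_0-VH_0A_i\|&\leq\|X_iV-VA_i\|+\|[A_i,H_0]\|\leq2\eta.
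\end{align*}
The same estimates hold with $A_i,A_i',X_i$ replaced by their adjoints. If $P$ is the projection onto $\mathcal N$, then
\[(X_i')^\ast VH_0-VH_0A_i^\ast=P(X_i^\ast VH_0-VH_0A_i^\ast).\]
So both errors for $W$ are at most $2\sqrt2\,\eta\leq\ve$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{norm matrix}]
We may assume that $\ve<1$. We choose the constants in the following order.
\begin{enumerate}
\item Take $\delta_1,K_1$ from Lemma \ref{absorb} for $\ve/2$, and put $\eta=\min(\ve/4,\delta_1/8)$.
\item Take $\delta_2,K_2$ from Lemma \ref{glue} for $\eta$.
\item Choose $\beta>0$ with $(1+K_1)K_2\beta^2\leq\ve$.
\item Take $\delta_3,m$ from Theorem \ref{HS matrix} for $\beta$, and put $\delta=\min(\delta_2,\delta_3)$.
\end{enumerate}
Let $A$ be $\delta$-commuting and put $\hat A=A\otimes I_m$. By Theorem \ref{HS matrix}, Lemma \ref{glue} and (\ref{summand}), we have $\hat A\oplus C'\approx_{2\eta}Y$, where $Y$ is commuting and $C'$ has size at most $K_2\beta^2mn$. In particular $C'$ is $8\eta$-commuting.

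Lemma \ref{absorb} now gives a commuting $D$ with $C'\oplus D\approx_{\ve/2}0\oplus D$. The commuting tuple $C=0\oplus D$ has size at most $\ve mn$, and
\[\hat A\oplus C\approx_{\ve/2}\hat A\oplus C'\oplus D\approx_{\ve/2}Y\oplus D.\qedhere\]
\end{proof}

\section{Flexible Stability for Unitaries and Amenable Groups}\label{flexible section}

An \emph{asymptotic representation} of a countable group $\Gamma$ is a sequence of maps $\varphi_n:\Gamma\to U(k_n)$ such that $\varphi_n(gh)-\varphi_n(g)\varphi_n(h)\to0$ for all $g,h$, in a specified norm.

The group is \emph{Hilbert--Schmidt stable} if, for each asymptotic representation in $\|\cdot\|_2$, there are representations $\pi_n:\Gamma\to U(k_n)$ with $\|\pi_n(g)-\varphi_n(g)\|_2\to0$ for all $g$. Following \cite{LS}, it is \emph{flexibly stable in the operator norm} if, for each asymptotic representation in $\|\cdot\|$, there are unitary representations $\pi_n$ of dimension $k_n+o(k_n)$ and isometries $W_n$ with $\|W_n^\ast\pi_n(g)W_n-\varphi_n(g)\|\to0$ for all $g$.

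Lifting properties and residual finite dimensionality are known to give such representations if their dimension is unrestricted (\cite{ES, FFW}). Nuclearity bounds that dimension linearly, and this lets us repeat the proof of Lemma \ref{glue}. We abbreviate ``unital completely positive'' as ``ucp'' and refer to \cite{BO} for the standard facts about these maps.

\begin{prop}\label{nuclear}
Let $\B$ be a separable, unital, nuclear, residually finite dimensional $C^\ast$-algebra. Let $\varphi_n:\B\to M_{k_n}(\C)$ be ucp maps and $\pi_n:\B\to M_{k_n}(\C)$ unital $\ast$-homomorphisms with $\|\varphi_n(b)-\pi_n(b)\|_2\to0$ for all $b$. Then there are unital representations $\sigma_n$ of dimension $o(k_n)$ (possibly zero) and isometries $W_n$ such that
\[\|W_n^\ast(\pi_n\oplus\sigma_n)(b)W_n-\varphi_n(b)\|\to0\qquad\text{for all }b\in\B.\]
\end{prop}
\begin{proof}
By a diagonal argument, it suffices to fix $\ve>0$ and a finite set $\mathcal S\subset\B$ of contractions, and to achieve an error of $4\ve$ on $\mathcal S$ with $\dim\sigma_n=o(k_n)$.

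By nuclearity there are ucp maps $\alpha:\B\to M_l(\C)$ and $\alpha':M_l(\C)\to\B$ with $\|\alpha'\alpha(b)-b\|<\ve$ on $\mathcal S$. Since $\B$ is residually finite dimensional, the Stinespring representation of $\alpha$ is a pointwise strong limit of finite dimensional representations (\cite{EL92}). So $\alpha$ is a pointwise norm limit of compressions of unital finite dimensional representations. We obtain a unital $\ast$-homomorphism $\rho:\B\to M_q(\C)$ and a ucp map $\psi:M_q(\C)\to\B$ with $\|\psi\rho(b)-b\|\leq\ve$ on $\mathcal S$.

Let $\Lc_n$ be the span of the spectral subspaces for $(\ve,\infty)$ of the operators $|\varphi_n(b)-\pi_n(b)|$ with $b\in\mathcal S$. Then $\dim\Lc_n=o(k_n)$. Lemma \ref{cutoff}, applied to $\varphi_n(\mathcal S)$ and $\Lc_n$, gives $H_0,H_1$ with $\rank H_0=o(k_n)$.

The completely positive map $x\mapsto H_0\varphi_n(\psi(x))H_0$ on $M_q(\C)$ has the form $x\mapsto V^\ast(x\otimes I_p)V$ with $p\leq q\rank H_0$. Here $V^\ast V=H_0^2$, so $W_n\xi=(H_1\xi,V\xi)$ is an isometry. The representation $\sigma_n=\rho\otimes I_p$ has dimension at most $q^2\rank H_0=o(k_n)$. For $b\in\mathcal S$,
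\[W_n^\ast(\pi_n\oplus\sigma_n)(b)W_n=H_1\pi_n(b)H_1+H_0\varphi_n(\psi\rho(b))H_0.\]
This is within $2\ve$ of $H_1\varphi_n(b)H_1+H_0\varphi_n(b)H_0$, which is within $2\ve$ of $\varphi_n(b)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{unitary matrix}]
Suppose that for some $\ve>0$ there are counterexamples $U_{i,n}\in M_{k_n}(\C)$ whose commutators tend to $0$. Let $\B=C(\mathbb T^d)$ (resp.\ $C([-1,1]^d)$), with coordinate functions $z_i$. The $U_{i,n}$ define a $\ast$-homomorphism $\B\to\prod_nM_{k_n}(\C)/\bigoplus_nM_{k_n}(\C)$. By the Choi--Effros theorem it lifts to ucp maps $\varphi_n$. These are asymptotically multiplicative, and $\|\varphi_n(z_i)-U_{i,n}\|\to0$.

By \cite{HadwinLi, Glebsky}, there are commuting unitaries (resp.\ self-adjoint contractions) within $o(1)$ of the $U_{i,n}$ in $\|\cdot\|_2$. They define the $\pi_n$ needed in Proposition \ref{nuclear}. Put $\pi_n'=\pi_n\oplus\sigma_n$. For every $b\in\B$,
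\[\|(I-W_nW_n^\ast)\pi_n'(b)W_n\|^2=\|\varphi_n(b^\ast b)-\varphi_n(b)^\ast\varphi_n(b)\|+o(1)\to0.\]
So the commuting matrices $\pi_n'(z_i)$ are asymptotically block diagonal, with first block $U_{i,n}+o(1)$ and second block of size $o(k_n)$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{amenable}]
Let $\Gamma$ be countable and amenable. Then $C^\ast(\Gamma)$ is nuclear, and its canonical trace $\tau_0$ is faithful. Hadwin and Shulman (\cite{HadwinShulman}) proved that $\Gamma$ is Hilbert--Schmidt stable if and only if every tracial state on $C^\ast(\Gamma)$ is a pointwise limit of normalized traces of finite dimensional representations.

Suppose that $\Gamma$ is Hilbert--Schmidt stable. The criterion applied to $\tau_0$ shows that $C^\ast(\Gamma)$ is residually finite dimensional. By the Choi--Effros theorem, an asymptotic representation in the operator norm agrees up to $o(1)$, at each group element, with a sequence of ucp maps on $C^\ast(\Gamma)$. Hilbert--Schmidt stability supplies the $\pi_n$ of Proposition \ref{nuclear}, and that proposition gives flexible stability.

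For the converse we use the trace argument of \cite[Section 3]{LS}. The algebra $C^\ast(\Gamma)$ satisfies the universal coefficient theorem (\cite{Tu}), so its faithful tracial states are quasidiagonal (\cite[Theorem A]{TWW}). Let $\tau$ be any tracial state and $0<t<1$. Then $\tau_t=(1-t)\tau+t\tau_0$ is faithful, so it is the pointwise limit of the normalized traces of an asymptotic representation in the operator norm. If $\Gamma$ is flexibly stable, the representations that correct it have the same limiting trace, because only $o(k_n)$ dimensions are added. Letting $t\to0$ verifies the criterion for $\tau$.
\end{proof}

\begin{remark}
Finitely generated virtually nilpotent groups are Hilbert--Schmidt stable (\cite{LV}). So they are flexibly stable in the operator norm. This includes $\Z^d$, the discrete Heisenberg groups and the crystallographic groups in every dimension.
\end{remark}

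\begin{thebibliography}{99}
\bibitem{Arveson} W. Arveson, \emph{Notes on extensions of $C^\ast$-algebras}, Duke Math. J. 44 (1977).
\bibitem{BK} M. Bansil and I. Kachkovskiy, \emph{On almost commuting matrices with respect to the normalized Hilbert--Schmidt norm}, arXiv:2608.31000.
\bibitem{Berg} I. D. Berg, \emph{On approximation of normal operators by weighted shifts}, Michigan Math. J. 21 (1975).
\bibitem{BL} D. P. Blecher and L. E. Labuschagne, \emph{Applications of the Fuglede--Kadison determinant: Szeg\H{o}'s theorem and outers for noncommutative $H^p$}, Trans. Amer. Math. Soc. 360 (2008).
\bibitem{Brown} L. G. Brown, \emph{Lidskii's theorem in the type II case}, in Geometric Methods in Operator Algebras, Pitman Res. Notes Math. 123, 1986.
\bibitem{BO} N. P. Brown and N. Ozawa, \emph{$C^\ast$-Algebras and Finite-Dimensional Approximations}, Amer. Math. Soc., 2008.
\bibitem{Chirka} E. M. Chirka, \emph{Complex Analytic Sets}, Kluwer, 1989.
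\bibitem{Choi} M.-D. Choi, \emph{Almost commuting matrices need not be nearly commuting}, Proc. Amer. Math. Soc. 102 (1988).
\bibitem{Davidson} K. R. Davidson, \emph{Almost commuting Hermitian matrices}, Math. Scand. 56 (1985).
\bibitem{davidson} K. R. Davidson, the absorption theorem in \cite{Davidson}.
\bibitem{DKU} K. Dykema and A. Krishnaswamy-Usha, \emph{Angles between Haagerup--Schultz projections and spectrality of operators}, J. Funct. Anal. 281 (2021).
\bibitem{ES} C. Eckhardt and T. Shulman, \emph{On amenable Hilbert--Schmidt stable groups}, J. Funct. Anal. 285 (2023).
\bibitem{EL89} R. Exel and T. A. Loring, \emph{Almost commuting unitary matrices}, Proc. Amer. Math. Soc. 106 (1989).
\bibitem{EL92} R. Exel and T. A. Loring, \emph{Finite-dimensional representations of free product $C^\ast$-algebras}, Internat. J. Math. 3 (1992).
\bibitem{FK} N. Filonov and I. Kachkovskiy, \emph{A Hilbert--Schmidt analog of Huaxin Lin's theorem}, arXiv:1008.4002.
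\bibitem{FFW} F. Fournier-Facio and R. Willett, \emph{The local lifting property, property FD, and stability of approximate representations}, arXiv:2603.18456.
\bibitem{FugledeKadison} B. Fuglede and R. V. Kadison, \emph{Determinant theory in finite factors}, Ann. of Math. 55 (1952).
\bibitem{Gerstenhaber} M. Gerstenhaber, \emph{On dominance and varieties of commuting matrices}, Ann. of Math. 73 (1961).
\bibitem{Glebsky} L. Glebsky, \emph{Almost commuting matrices with respect to normalized Hilbert--Schmidt norm}, arXiv:1002.3082.
\bibitem{Guralnick} R. M. Guralnick, \emph{A note on commuting pairs of matrices}, Linear Multilinear Algebra 31 (1992).
\bibitem{HS07} U. Haagerup and H. Schultz, \emph{Brown measures of unbounded operators affiliated with a finite von Neumann algebra}, Math. Scand. 100 (2007).
\bibitem{HS09} U. Haagerup and H. Schultz, \emph{Invariant subspaces for operators in a general II$_1$-factor}, Publ. Math. IH\'ES 109 (2009).
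\bibitem{HadwinLi} D. Hadwin and W. Li, \emph{A note on approximate liftings}, arXiv:0804.1387.
\bibitem{HadwinShulman} D. Hadwin and T. Shulman, \emph{Stability of group relations under small Hilbert--Schmidt perturbations}, J. Funct. Anal. 275 (2018).
\bibitem{Halmos} P. R. Halmos, \emph{Some unsolved problems of unknown depth about operators on Hilbert space}, Proc. Roy. Soc. Edinburgh Sect. A 76 (1976).
\bibitem{Herrera} D. Herrera, \emph{A projection characterization and symmetry bootstrap for elements of a von Neumann algebra that are nearby commuting elements}, arXiv preprint, December 2024.
\bibitem{Ioana} A. Ioana, \emph{Almost commuting matrices and stability for product groups}, arXiv:2108.09589.
\bibitem{KS} I. Kachkovskiy and Y. Safarov, \emph{Distance to normal elements in $C^\ast$-algebras of real rank zero}, J. Amer. Math. Soc. 29 (2016).
\bibitem{LV} A. Levit and I. Vigdorovich, \emph{Characters of solvable groups, Hilbert--Schmidt stability and dense periodic measures}, Math. Ann. 389 (2024).
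\bibitem{Lin} H. Lin, \emph{Almost commuting selfadjoint matrices and applications}, Fields Inst. Commun. 13 (1997).
\bibitem{LoringShulman} T. A. Loring and T. Shulman, \emph{Lifting algebraic contractions in $C^\ast$-algebras}, Oper. Theory Adv. Appl. 233 (2014).
\bibitem{LS} A. Lubotzky and G. Salomon, \emph{$\Z^2$ is flexibly stable in the operator norm}, arXiv:2607.17578.
\bibitem{Rosenthal} P. Rosenthal, \emph{Are almost commuting matrices near commuting matrices?}, Amer. Math. Monthly 76 (1969).
\bibitem{Rota} G.-C. Rota, \emph{On models for linear operators}, Comm. Pure Appl. Math. 13 (1960).
\bibitem{Schultz} H. Schultz, \emph{Brown measures of sets of commuting operators in a type II$_1$ factor}, J. Funct. Anal. 236 (2006).
\bibitem{TWW} A. Tikuisis, S. White and W. Winter, \emph{Quasidiagonality of nuclear $C^\ast$-algebras}, Ann. of Math. 185 (2017).
\bibitem{Tu} J.-L. Tu, \emph{La conjecture de Baum--Connes pour les feuilletages moyennables}, $K$-Theory 17 (1999).
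\bibitem{Voiculescu} D. Voiculescu, \emph{Asymptotically commuting finite rank unitary operators without commuting approximants}, Acta Sci. Math. (Szeged) 45 (1983).
\bibitem{VoiculescuQD} D. Voiculescu, \emph{A note on quasi-diagonal $C^\ast$-algebras and homotopy}, Duke Math. J. 62 (1991).
\end{thebibliography}

\end{document}
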